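\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}}

\title[Higher order structure of the free boundary]
{The higher order structure of the free boundary in the fractional obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We describe the free boundary of the fractional obstacle problem in $\R^{n+1}$,
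for every $s\in(0,1)$, up to sets of Hausdorff dimension $n-2$.
If the obstacle is analytic, then outside such a set
\begin{itemize}
\item[(i)] the free boundary is contained in countably many $C^\infty$ hypersurfaces of $\R^n$;
\item[(ii)] the blow-up is unique and the solution has expansions of every order.
\end{itemize}
For $C^\infty$ obstacles the same holds at the points with finite order of contact.
For $C^{k+1}$ obstacles the points of frequency $\lambda<k+1$ are covered, up to
dimension $n-2$, by hypersurfaces of class $C^{k+2-\lambda}$, with an arbitrarily
small loss when $\lambda$ is an integer.
\end{abstract}
\maketitle

\section{Introduction}

Optimal stopping of jump processes, equilibria of particles with Riesz interaction
and the Signorini problem of elasticity all lead to the equation
\[
\min\{(-\Delta)^sw,\;w-\varphi\}=0\quad\text{in }\R^n,\qquad s\in(0,1),
\]
where $\varphi$ is a given obstacle. The extension of Caffarelli and Silvestre
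\cite{CS} makes the problem local. Let $n\ge2$, write $x=(x',y)\in\R^n\times\R$, and set
\[
a:=1-2s,\qquad d\fm:=|y|^a\,dx,\qquad L_a:=\operatorname{div}(|y|^a\nabla\,\cdot\,),
\qquad B_r':=B_r\cap\{y=0\}.
\]
We study functions $u\in H^1(B_1,\fm)$, even in $y$, such that
\begin{equation}\label{e:pb}
\begin{cases}
u\ge\varphi&\text{on }B_1',\\
L_au\le0&\text{in }B_1,\\
L_au=0&\text{in }B_1\setminus\{y=0,\ u=\varphi\},
\end{cases}
\end{equation}
with $\varphi\in C^{k+1}(B_1')$, $2\le k\le\infty$. The free boundary $\Gamma(u)$
is the relative boundary of $\{u=\varphi\}$ in $B_1'$.

Let $\tilde\varphi$ be the almost $L_a$-harmonic extension of $\varphi$ given by
Lemma~\ref{l:ext}, and put
\[
v:=u-\tilde\varphi,\qquad M(x_0,r):=\sup_{B_r(x_0)}|v|.
\]
The points with order of contact less than $k+1$ form the set
\[
\Gamma_*(u):=\Big\{x_0\in\Gamma(u):\ \liminf_{r\downarrow0}r^{-\kappa}M(x_0,r)>0
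\text{ for some }\kappa<k+1\Big\}.
\]
It is the union of the sets $\Gamma_{\varphi,\theta}(u)$ of \cite{FoSp22}. For
smooth obstacles the rest of $\Gamma(u)$ has no structure in general \cite{FR21}.
At $x_0\in\Gamma_*(u)$ the blow-ups of $v$ are homogeneous of a degree
$\lambda(x_0)$, the frequency. We write $\Gamma_\lambda(u)$ for the points of
frequency $\lambda$. The frequencies that occur in two dimensions are
\[
\cF:=\{2m,\ 2m-1+s,\ 2m+2s\}_{m\ge1},
\]
and $q_\lambda(t,y)$ denotes the corresponding planar solution. The following is
known about these classes of points.
\begin{itemize}
\item[(i)] Frequency $1+s$: these points form a $C^{1,\alpha}$ hypersurface
\cite{CSS}, which is smooth if $\varphi$ is \cite{JN,KRS}.
\item[(ii)] Frequency $2m$: these points lie in countably many $C^1$ manifolds
\cite{GP,GR}. For analytic obstacles, Fern\'andez-Real and Jhaveri \cite{FJ}
obtained $C^2$ manifolds up to a lower dimensional set.
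\item[(iii)] Frequency $2m+2s$: these points lie in countably many $C^{1,\alpha}$
manifolds \cite{SY,CV,CC}. Fern\'andez-Real \cite{FR26} has recently shown, for
$s=1/2$, that they can occur on the free boundary.
\end{itemize}
As for the free boundary as a whole, Focardi and Spadaro \cite{FoSp18,FoSp22} proved
that $\Gamma_*(u)$ is covered by countably many $C^1$ hypersurfaces up to an
$\cH^{n-1}$-null set, and that $\lambda(x_0)\in\cF$ outside a set of dimension $n-2$.
For almost everywhere uniqueness of blow-ups see also \cite{CSV}.
The strongest result we know is due to Franceschini and Serra \cite{FS} and concerns
$s=1/2$, $\varphi=0$. Outside a set of dimension $n-2$, the solution differs from its
blow-up by $O(|x-x_0|^{\lambda+1})$ and the free boundary is covered by $C^{1,1}$
hypersurfaces. They leave open the passage from $C^{1,1}$ to $C^\infty$.
For the singular set of the classical obstacle problem, the analogous $C^\infty$
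statement is a theorem of Franceschini and Zato\'n \cite{FZ}.

We obtain the $C^\infty$ covering for every $s$. The statement is simplest for
analytic obstacles.

\begin{theorem}\label{t:an}
Let $u$ solve \eqref{e:pb} with $\varphi$ real analytic. Then there are a set
$\Sigma(u)$ of Hausdorff dimension at most $n-2$ and countably many $C^\infty$
hypersurfaces $M_i\subset\R^n$ such that
\[
\Gamma(u)\setminus\Sigma(u)\subset\bigcup_{i\in\N}M_i .
\]
\end{theorem}

This is a special case of the main result.

\begin{theorem}\label{t:main}
Let $u$ solve \eqref{e:pb} with $\varphi\in C^{k+1}(B_1')$, $2\le k\le\infty$.
There is a set $\Sigma(u)\subset\Gamma_*(u)$ of Hausdorff dimension at most $n-2$,
outside which the frequency belongs to $\cF$, with the following properties.
Let $\lambda\in\cF$ and let $\gamma\in(\lambda,k+1]$ be finite, with $\gamma<k+1$ if
$\lambda$ is an integer.
\begin{itemize}
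\item[(i)] For every $x_0\in\Gamma_\lambda(u)\setminus\Sigma(u)$ there is a solution
$P$ of the zero obstacle problem near $x_0$, with frequency $\lambda$ along an
analytic hypersurface of $\R^n$ through $x_0$, such that
\[
v(x)=P(x)+O(|x-x_0|^\gamma).
\]
Moreover, for some $c>0$ and some unit vector $e\in\R^n$,
\[
v(x)=c\,q_\lambda\big((x'-x_0)\cdot e,\,y\big)+O\big(|x-x_0|^{\min\{\gamma,\lambda+1\}}\big).
\]
\item[(ii)] The set $\Gamma_\lambda(u)\setminus\Sigma(u)$ is covered by countably many
hypersurfaces of $\R^n$ of class $C^{1+\gamma-\lambda}$. If $k=\infty$, it is covered
by countably many hypersurfaces of class $C^\infty$.
\end{itemize}
\end{theorem}

Theorem~\ref{t:main} improves \cite[Theorem~1.2]{FoSp22}, under the same hypotheses,
both in the regularity of the hypersurfaces and in the size of the set left uncovered.
The $C^\infty$ covering is new already for $s=1/2$ and $\varphi=0$. The exponent
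$k+2-\lambda$ is the natural one, see Remark~\ref{r:sharp}. As in \cite{FS,FZ}, the
result is a covering: we do not prove that $\Sigma(u)$ is closed, nor that the free
boundary is itself a manifold near the remaining points.

The proof treats the three families of frequencies together and uses no monotonicity
formula other than Almgren's. We first construct, by Hadamard's method of transport
equations \cite{Ha}, exact solutions that have frequency $\lambda$ along a curved
hypersurface. Solutions of the linearized problem are tangent to this family, except
for finitely many low angular modes. Those modes vanish at the scales where
$\Gamma_\lambda(u)$ looks more than $(n-2)$-dimensional. The distinction between such
scales and the others comes from \cite{FS}, and the control of low modes through nearby
singular points goes back to Simon \cite{Si93}. In \cite{FS} the good scales must have
positive density. Here any sequence of them is enough, and it yields the expansions of
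all orders. This is achieved by blowing up at the worst scale, in the spirit of
\cite{Si97}. For $\lambda=2m$ and $s>1/2$ the limit problem is not linear: it is the
very thin obstacle problem found in \cite{FJ}.

\section{$C^{k+1}$ obstacles}

All functions are even in $y$, and the spaces $L^2$, $H^1$ are taken with respect to
$\fm$. We call $\{y=0\}$ the thin space. The theorems are local, so we may assume that
the derivatives of $\varphi$ are bounded.

\subsection{Extension of the obstacle}

\begin{lemma}\label{l:ext}
There is $\tilde\varphi\in C^{k+1}$ with $\tilde\varphi(\cdot,0)=\varphi$ and
$L_a\tilde\varphi=-f\fm$, where
\begin{equation}\label{e:f}
|f(x)|\le C|y|^{k-1}.
\end{equation}
If $k=\infty$, then \eqref{e:f} holds with every finite $k$ and $C=C(k)$.
\end{lemma}
\begin{proof}
A polynomial $Q(x')$ has the $L_a$-harmonic extension $\sum_jc_jy^{2j}\Delta^jQ$,
where $c_0=1$ and $c_j=-c_{j-1}/(4j(j-s))$. If $k=\infty$, apply Borel's lemma to the
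formal series $\sum_jc_jy^{2j}\Delta^j\varphi$. If $k<\infty$, set
$\tilde\varphi(x',y):=\int\varphi(x'+yz)K(z)\,dz$, with $K\in C_c^\infty(B_1')$ radial.
By Pizzetti's formula, we can prescribe finitely many moments of $K$ so that this
operation gives the above extension on polynomials of degree at most $k$. To estimate
$f(x',y)$ we may then subtract from $\varphi$ its Taylor polynomial of order $k$ at
$x'$. After this, $|D^2\tilde\varphi|+|y^{-1}\de_y\tilde\varphi|\le C|y|^{k-1}$ at $(x',y)$.
\end{proof}

When $k=\infty$, estimates involving $k$ are used with a sufficiently large finite value.

\subsection{Compactness and the zero obstacle problem}

A continuous function $w\in H^1_\loc$ is a \emph{solution with source}
$f\in L^\infty_\loc$ if $w\ge0$ on the thin space and $L_aw=f\fm-\nu$, where $\nu\ge0$
is a measure concentrated on $\{y=0,\ w=0\}$. If $f=0$ we just say \emph{solution}.
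Thus $v$ is a solution with a source satisfying \eqref{e:f}.

If $w_1,w_2$ have sources $f_1,f_2$, then $L_a|w_1-w_2|\ge-|f_1-f_2|\fm$, since
$\nu_1$ does not charge $\{w_1>w_2\}$, and symmetrically. By \cite{FKS},
\begin{equation}\label{e:sup}
\sup_{B_1}|w_1-w_2|\le C\big(\|w_1-w_2\|_{L^2(B_2)}+\|f_1-f_2\|_{L^\infty(B_2)}\big).
\end{equation}
By the maximum principle, a solution with source $f$ in a ball is within
$C\|f\|_\infty$ of the solution with the same boundary values. Hence, by the estimates
of \cite{CSS}, a locally bounded sequence whose sources tend to zero has a subsequence
converging locally uniformly to a solution.

We use four known facts on solutions, valid for all $n\ge1$ and $s\in(0,1)$.
\begin{itemize}
\item[(Z1)] An entire solution with $|w|\le C|x|^\gamma$ on $\R^{n+1}$ is
$\gamma$-homogeneous. This follows from Almgren's monotonicity formula \cite{CSS,FoSp18}.
\item[(Z2)] A nonzero $\lambda$-homogeneous solution, $\lambda\in\cF$, that is invariant
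along an $(n-1)$-dimensional subspace of $\R^n$ equals $c\,q_\lambda(x'\cdot e,y)$ with
$c>0$, $|e|=1$ \cite[Proposition~A.1]{FoSp18}.
\item[(Z3)] The points of the thin space where a nonzero solution in a ball vanishes to
order greater than $2s$ form a set of dimension at most $n-1$. This is Almgren's
stratification of the nodal set \cite[Section~8]{FoSp18}.
\item[(Z4)] If $s<1/2$, no nonzero homogeneous solution has degree in an interval
$(i+2s,i+1)$, $i=0,1,\dots$ \cite[Theorem~1.6]{CC}.
\end{itemize}
The reason for (Z4) is short. A homogeneous solution is an eigenfunction on the sphere
minus its contact set. The eigenvalues of that domain lie between the Neumann and the
Dirichlet eigenvalues of the half-sphere, which correspond to the degrees $i$ and $i+2s$
with equal multiplicities.

\subsection{The frequency}

\begin{proposition}[\cite{FoSp22}]\label{p:freq}
Every $x_0\in\Gamma_*(u)$ has a frequency $\lambda=\lambda(x_0)\in[1+s,k+1)$ such that:
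\begin{itemize}
\item[(a)] for every $r_i\downarrow0$, a subsequence of $v(x_0+r_i\,\cdot)/M(x_0,r_i)$
converges locally uniformly to a nonzero $\lambda$-homogeneous solution;
\item[(b)] for some $C=C(x_0)$ we have $B_{1/C}(x_0)\subset B_1$ and
\begin{equation}\label{e:growth}
M(x_0,\rho)\le C(\rho/r)^\lambda M(x_0,r)\qquad\text{for }0<\rho\le r\le1/C.
\end{equation}
\end{itemize}
Moreover, $\lambda(x_0)\in\cF$ outside a set of dimension at most $n-2$.
\end{proposition}
\begin{proof}
We only translate the notation. The function $u_{x_0}$ of \cite{FoSp22} differs from
$v$ by $O(|x-x_0|^{k+1})$. Since $|v|$ is a subsolution up to the source, its supremum
on a ball is controlled by its $L^2$ norm on a surrounding annulus. Hence
$\Gamma_*(u)=\bigcup_\theta\Gamma_{\varphi,\theta}(u)$. By
\cite[Proposition~3.11]{FoSp22}, $e^{Cr^\theta}I_{u_{x_0}}(r)$ is nondecreasing for
small $r$, and $\lambda$ is its limit at $0$. With the compactness in
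\cite[Corollaries~3.15, 3.16]{FoSp22} this gives (a), and shows that $M(x_0,r)^2$ is
comparable to $r^{-n-a}H_{u_{x_0}}(r)$. The logarithmic derivative of the latter is
$2I_{u_{x_0}}(r)/r\ge2(\lambda-Cr^\theta)/r$, which gives (b). The last assertion is
contained in \cite[Theorem~1.2]{FoSp22}.
\end{proof}

\section{Model solutions}

From now on $\lambda\in\cF$ is fixed, $\lambda<k+1$, and $q:=q_\lambda$. We write
$x'=(\xi,t)\in\R^{n-1}\times\R$ and $(t,|y|)=\rho(\cos\vartheta,\sin\vartheta)$, and we
set $S:=\{\rho=0\}$. We distinguish three types:
\[
\begin{array}{llll}
\text{I:}&\lambda=2m,&Z:=\emptyset,&(s_+,s_-):=(0,0),\\
\text{II:}&\lambda=2m-1+s,&Z:=\{t\le0,\ y=0\},&(s_+,s_-):=(0,s),\\
\text{III:}&\lambda=2m+2s,&Z:=\{y=0\},&(s_+,s_-):=(s,s).
\end{array}
\]
A \emph{linear solution} in a ball $B$ centred on $S$ is a function $w\in H^1_\loc(B)$
with zero trace on $Z$ and $L_aw=0$ in $B\setminus Z$.

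\subsection{Homogeneous linear solutions}

For $\mu=s_++s_-+i$, $i=0,1,\dots$, let $\Psi_\mu(t,y)$ be a nonzero multiple of
\[
(\rho-t)^{s_+}(\rho+t)^{s_-}\rho^i\,J_i(t/\rho),
\]
where $J_i$ is the Jacobi polynomial with parameters $(2s_+-s,\,2s_--s)$. By Jacobi's
equation, $\Psi_\mu$ is a $\mu$-homogeneous linear solution. The angular parts form an
orthogonal basis of $L^2((0,\pi),\sin^a\vartheta\,d\vartheta)$, with simple eigenvalues
$\mu(\mu+a)$. So every homogeneous linear solution independent of $\xi$ is a multiple of
some $\Psi_\mu$. (The only other candidate is $\rho^{-a}$ in type I with $a<0$, and it is
not $L_a$-harmonic across $S$.) Therefore we can normalize so that
\[
\Psi_\lambda=q,\qquad\de_t\Psi_\mu=\Psi_{\mu-1}\quad(i\ge1).
\]

Write $L_a\Psi_\mu=-\sigma_\mu(t)\,\cH^n|_{\{y=0\}}$. On the thin space minus $S$ we have
$q>0$, $\sigma_\lambda=0$ outside $Z$, and $q=0$, $\sigma_\lambda>0$ on $Z$.
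By homogeneity, for $\mu>\lambda$,
\begin{equation}\label{e:traces}
\Psi_\mu(t,0)=\frac t\mu\,\Psi_{\mu-1}(t,0),\qquad
\sigma_\mu(t)=\frac t{\mu-2s}\,\sigma_{\mu-1}(t).
\end{equation}
We also have $\max_{[-1,1]}|J_i|\le C(1+i)$ and $J_i(1)\ge1/(C(1+i))$
\cite[(4.1.1), Theorem~7.32.1]{Sz}. Using \eqref{e:traces} for $t>0$ we obtain
\begin{equation}\label{e:Psi}
|\Psi_{\lambda+j}|\le C(1+j)^2\,\frac{\rho^{\lambda+j}}{j!}\qquad(j\ge0).
\end{equation}

For a polynomial $Q(\xi)$ define polynomials $\hat b_j(\xi,t)$ by $\hat b_0=Q$ and
$2\de_t\hat b_j=-\Delta\hat b_{j-1}$, $\hat b_j(\xi,0)=0$ for $j\ge1$. Their degrees
decrease, and for $j\ge1$ their degree in $\xi$ is less than $\deg Q$. The finite sum
\begin{equation}\label{e:H}
H[\mu,Q]:=\sum_{j\ge0}\hat b_j\Psi_{\mu+j}=Q\,\Psi_\mu+O(\rho^{\mu+1})
\end{equation}
is a linear solution, because its image under $L_a$ telescopes. If $Q$ is homogeneous,
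so is $H[\mu,Q]$, with degree $\mu+\deg Q$. Moreover
$\de_\xi H[\mu,Q]=H[\mu,\de_\xi Q]$.

\begin{lemma}\label{l:lin}
Let $w\in L^2(B_R)$ be a linear solution.
\begin{itemize}
\item[(a)] Every $\de_\xi^\alpha w$ is a linear solution, and for $r<R$
\[
\|\de^\alpha_\xi w\|_{L^2(B_r)}\le\big(C|\alpha|/(R-r)\big)^{|\alpha|}\|w\|_{L^2(B_R)}.
\]
\item[(b)] $w$ is the sum in $H^1_\loc(B_R)$ of homogeneous linear solutions of distinct
degrees, which are orthogonal in $L^2(B_r)$ for every $r\le R$.
\item[(c)] Every homogeneous linear solution is a finite sum $\sum_\mu H[\mu,Q_\mu]$ with
uniquely determined homogeneous $Q_\mu$. In particular its degree lies in
$\lambda+\mathbb Z$.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), apply Caccioppoli's inequality to difference quotients and iterate. Item (b) is
the expansion in eigenfunctions of the weighted spherical Laplacian with Dirichlet
condition on $Z$. For (c), let $h$ be homogeneous. Linear solutions are locally bounded
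\cite{FKS}, so $\de_\xi^\alpha h=0$ when $|\alpha|$ exceeds the degree. Thus $h$ is a
polynomial in $\xi$. Its top order coefficients are homogeneous linear solutions
independent of $\xi$, so its top order part is $Q(\xi)\Psi_\mu$ for some $\mu$ and $Q$.
Subtract $H[\mu,Q]$ and argue by induction on the degree in $\xi$. Uniqueness follows
from \eqref{e:H}.
\end{proof}

For an integer $N\ge0$ we set
\[
T_N:=\operatorname{span}\{H[\mu,Q]:\ \mu\ge\lambda-1,\ \mu+\deg Q\le\lambda+N\}.
\]

\subsection{Solutions with a curved edge}

A \emph{parameter} of order $N$ is a triple $\pi=(c,e,p)$. Here $c>0$, $e\in\R^n$ is a
unit vector, and $p=(g,\omega_0,\dots,\omega_N)$ consists of polynomials on $\R^n$,
constant in the direction $e$, with $\deg g\le N+1$ and $\deg\omega_j\le N-j$. We put
$\omega_j:=0$ for $j>N$, fix a rotation invariant norm $|p|$, and write
$\pi_0:=(1,e_n,0)$. We call $\pi$ \emph{normalized} if $\nabla g(0)=0$ and
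$\omega_0(0)=0$. The normalized parameters form a finite dimensional manifold.

The \emph{edge} of $\pi$ is $\cG:=\{x'\cdot e=g(x')\}$. Let $d(x')$ be the signed
distance from $\cG$, increasing in the direction $e$. Set $b_{-1}:=0$ and solve, along
the normals to $\cG$,
\begin{equation}\label{e:transport}
2\nabla d\cdot\nabla b_j+b_j\Delta d=-\Delta b_{j-1},\qquad
b_0=c(1+\omega_0),\quad b_j=c\,\omega_j\ \ (j\ge1)\quad\text{on }\cG .
\end{equation}
The \emph{model} with parameter $\pi$ is
\begin{equation}\label{e:model}
P_\pi(x',y):=\sum_{j\ge0}b_j(x')\,\Psi_{\lambda+j}(d(x'),y).
\end{equation}
For $p=0$ it equals $c\,q(x'\cdot e,y)$. Translates and rotations of models are models,
and
\begin{equation}\label{e:scale}
P_{(c,e,p)}(rx)=r^\lambda P_{(c,e,p^r)}(x),\qquad
p^r:=\big(r^{-1}g(r\,\cdot),\,(r^j\omega_j(r\,\cdot))_j\big).
\end{equation}
In types I and III, the parameter $(c,-e,(-g,((-1)^j\omega_j)_j))$ gives the same model
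as $\pi$. We use this symmetry to choose the sign of $e$.

\begin{proposition}\label{p:model}
For every $R\ge1$ there is $\eta(R)>0$ such that, for $|p|\le\eta(R)$, the series
\eqref{e:model} converges in $\bar B_R$ and the following holds.
\begin{itemize}
\item[(a)] $P_\pi$ is a solution in $B_R$, $|P_\pi|\le Cc\,(d^2+y^2)^{\lambda/2}$, and
\[
P_\pi(x',0)=c\,\mathsf b(x')\,q(d(x'),0),\qquad
L_aP_\pi=-c\,\tilde{\mathsf b}(x')\,\sigma_\lambda(d(x'))\,\cH^n|_{\{y=0\}}.
\]
The functions $\mathsf b,\tilde{\mathsf b}\ge1/2$ are smooth in $(\pi,x')$ and equal $1$
when $p=0$.
\item[(b)] The map $\pi\mapsto P_\pi\in C^0(\bar B_R)$ is $C^1$. Restricted to normalized
parameters, its differential at $\pi_0$ is an isomorphism onto $T_N$.
\item[(c)] If $\pi$ is normalized and $P_\pi$ is $\lambda$-homogeneous in $B_1$, then $p=0$.
\end{itemize}
\end{proposition}
\begin{proof}
We may take $c=1$ and $e=e_n$.

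\step1 Let $L$ be large, and use normal coordinates $(\xi,t)$ along $\cG$, so that $d=t$.
If $|p|$ is small depending on $L$, the change of coordinates is holomorphic in
$(\xi,t)$ and in the coefficients of $p$ on the complex domain
\[
\{\delta>0\},\qquad\delta:=L-\max_i|\xi_i|-|t|,
\]
and is as close to the identity as we wish. If $\mathcal J$ is its Jacobian,
\eqref{e:transport} reads
$2\de_t(\sqrt{\mathcal J}\,b_j)=-\sqrt{\mathcal J}\,\Delta b_{j-1}$. In these coordinates
the second order coefficients of $\Delta$ are bounded by $2$ and the first order ones
by $1/L$.

Suppose $j\ge1$ and $|b_{j-1}|\le K\delta^{1-j}$. Cauchy's estimates on polydiscs of
radius $\delta/(4j)$ give $|\Delta b_{j-1}|\le C_nj^2K\delta^{-j-1}$. Integrating along
the segment from $0$ to $t$ we get $|b_j|\le C_njK\delta^{-j}+2\sup|\omega_j|$.
Since $\omega_j=0$ for $j>N$, induction gives
\[
|b_j|\le C(L,N)\,j!\,(C_n/\delta)^j .
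\]
Choose $L$ large compared with $C_nR$. By \eqref{e:Psi}, the series \eqref{e:model}
converges geometrically in $\bar B_R$. By Cauchy's estimates the same is true after one
differentiation in $p$, and by Caccioppoli's inequality for $\Psi_{\lambda+j}$ the series
converges in $H^1$.

\step2 Since $|\nabla d|=1$, for any smooth $b(x')$ we have
\[
L_a\big(b\,\Psi_\mu(d,y)\big)=\big[\Psi_\mu\Delta b+\Psi_{\mu-1}(2\nabla d\cdot\nabla b+b\Delta d)\big]\fm
-b\,\sigma_\mu(d)\,\cH^n|_{\{y=0\}} .
\]
By \eqref{e:transport} the absolutely continuous parts telescope. By \eqref{e:traces},
the formulas in (a) hold with
\[
\mathsf b=\sum_{j\ge0}\frac{b_jd^j}{(\lambda+1)\cdots(\lambda+j)},\qquad
\tilde{\mathsf b}=\sum_{j\ge0}\frac{b_jd^j}{(\lambda-2s+1)\cdots(\lambda-2s+j)}.
\]
These functions are close to $1$ for small $|p|$. So $P_\pi$ is a solution, and (a) follows.

\step3 At $\pi_0$ we have $d=t$, $b_0=1$ and $b_j=0$ for $j\ge1$. Denote variations by a
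dot. Then $\dot d=\dot e\cdot\xi-\dot g(\xi)$, and \eqref{e:transport} linearizes to
$2\de_t\dot b_0=-\Delta\dot d$ and $2\de_t\dot b_j=-\Delta\dot b_{j-1}$. Hence
\[
\dot P=H[\lambda-1,\dot e\cdot\xi-\dot g]+H[\lambda,\dot c+\dot\omega_0]
+\sum_{j=1}^NH[\lambda+j,\dot\omega_j].
\]
Together with Lemma~\ref{l:lin}(c), this proves (b).

\step4 At a point of the thin space outside $\cG$, either $P_\pi$ or the density of
$-L_aP_\pi$ is positive. Thus $\cG$ is exactly the set of points of the thin space where
$P_\pi$ vanishes to order greater than $2s$. If $P_\pi$ is homogeneous, $\cG$ is a cone,
and the normalization gives $g=0$. Then $P_\pi=q+\sum_jH[\lambda+j,\omega_j]$ with
$\omega_0(0)=0$. Homogeneity forces every $\omega_j$ to vanish.
\end{proof}

We fix $\eta\le\eta(4)$ so small that $\sup_{B_1}|P_\pi|$ is comparable to $c$ whenever
$|p|\le\eta$.

\section{Main estimates on the limit problem}

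\subsection{Rigidity}

On each half-circle with $\xi$ and $\rho$ fixed, let $\Pi$ be the orthogonal projection
of $L^2(\sin^a\vartheta\,d\vartheta)$ onto the span of the angular parts of the
$\Psi_\mu$ with $\mu\le\lambda-2$. These are the \emph{low modes}. On balls centred on
$S$, the operator $\Pi$ is bounded in the supremum norm and is an orthogonal projection
for the Dirichlet form. It preserves the condition on $Z$ and commutes with dilations.
Hence it maps linear solutions to linear solutions.

The \emph{very thin case} is type I with $s>1/2$. In this case let $\bar w(\xi,\rho)$ be
the weighted angular mean of $w$, extended evenly in $\rho$, and set
$s':=s-1/2\in(0,1/2)$, so that $1-2s'=1+a$.

We define a class $\cL(B)$ as follows. In the very thin case, $w\in\cL(B)$ if $w-\bar w$
is a linear solution and $\bar w$ solves the zero obstacle problem in
$\R^{n-1}\times\R$ with exponent $s'$. In all other cases $\cL(B)$ consists of the linear
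solutions. In every case $\Pi$ preserves $\cL(B)$.

We call $\gamma>0$ \emph{nonresonant} if $\gamma\notin\lambda+\mathbb Z$ and, in the very
thin case, the fractional part of $\gamma$ exceeds $2s'$. We fix a nonresonant
$\beta\in(\lambda-2,\lambda-1)$.

\begin{lemma}\label{l:rigid}\
\begin{itemize}
\item[(a)] If $w\in\cL(\R^{n+1})$ and $|w|\le C|x|^\gamma$ with $\gamma$ nonresonant,
then $w=0$.
\item[(b)] Let $w\in\cL(B_R)$ be bounded. If the set of $z\in S\cap B_R$ at which
$w=O(|x-z|^\beta)$ has dimension greater than $n-2$, then $\Pi w=0$.
\item[(c)] If $w\in\cL(B_R)$, $R\ge2$ and $\Pi w=0$, there is $h\in T_N$ with
\[
\|w-h\|_{L^2(B_2)}\le CR^{-\lambda-N-1}\sup_{B_R}|w|,
\]
where $C$ does not depend on $R$.
\end{itemize}
\end{lemma}
\begin{proof}
In the very thin case we first note that $\bar w=0$. In (a) this follows from (Z1) and
(Z4). In (b) it follows from (Z3) in $\R^{n-1}\times\R$, since $\beta>2s'$. In (c) it is
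part of the hypothesis. So $w$ is always a linear solution, and we use Lemma~\ref{l:lin}.

(a) By orthogonality, the component $h$ of degree $\mu$ satisfies
$\|h\|_{L^2(B_1)}\le Cr^{\gamma-\mu}$ for all $r>0$. Since $\mu\ne\gamma$, $h=0$.

(b) Let $W:=\Pi w$. For $\mu\le\lambda-2$ and $z\in S\cap B_R$, the number
\[
c_\mu(z):=\frac{\langle W(z+\cdot),\Psi_\mu\rangle_{L^2(B_r)}}{\|\Psi_\mu\|^2_{L^2(B_r)}}
\]
does not depend on the small radius $r$, by Lemma~\ref{l:lin}(b). It is real analytic in
$z$, by Lemma~\ref{l:lin}(a). It vanishes wherever $w=O(|x-z|^\beta)$, because
$\beta>\mu$. The zero set of a nontrivial analytic function on $S\cap B_R$ has dimension
at most $n-2$, so $c_\mu\equiv0$.

Suppose that $W$ has a nonzero homogeneous component $h=\sum H[\mu,Q_\mu]$, and let $\mu$
be the least index with $Q_\mu\ne0$. Since $\Pi h=h$, \eqref{e:H} gives
$\mu\le\lambda-2$. Choose $\alpha$ with $|\alpha|=\deg Q_\mu$ and
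$\de^\alpha Q_\mu\neq0$. The other $Q_{\mu'}$ have lower degree, so the component of
degree $\mu$ of $\de_\xi^\alpha W$ is $(\de^\alpha Q_\mu)\Psi_\mu$. Then
$\de^\alpha c_\mu(0)\ne0$, a contradiction.

(c) Each homogeneous component of $w$ is annihilated by $\Pi$. By \eqref{e:H} it involves
only indices $\mu\ge\lambda-1$. So the sum $h$ of the components of degree at most
$\lambda+N$ belongs to $T_N$. The others have degree at least $\lambda+N+1$, and the
estimate follows by orthogonality.
\end{proof}

\subsection{Linearization}

In the next two statements, $v_i$ are solutions in $B_R$ with sources $f_i$, and
$P_i=P_{\pi_i}$ are models, not necessarily normalized. We assume that, for some
$\eps_i>0$,
\begin{equation}\label{e:setting}
\pi_i\to\pi_0,\qquad\eps_i\to0,\qquad|v_i-P_i|\le C\eps_i,\qquad
|f_i|\le o(\eps_i)\,|y|^{k-1}\quad\text{in }B_R .
\end{equation}

\begin{lemma}\label{l:limit}
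A subsequence of $w_i:=(v_i-P_i)/\eps_i$ converges in $L^2(B_R)$ to some $w\in\cL(B_R)$.
\end{lemma}
\begin{proof}
\step1 Write $L_av_i=f_i\fm-\nu_i$ and $L_aP_i=-\nu_i'$. Test the equation for $w_i$ with
$\zeta^2w_i$, where $\zeta\in C_c^\infty(B_R)$. Since $v_i\nu_i=P_i\nu_i'=0$, we get
\begin{equation}\label{e:cacc}
\int\nabla w_i\cdot\nabla(\zeta^2w_i)\,d\fm
+\eps_i^{-2}\int\zeta^2\,(P_i\,d\nu_i+v_i\,d\nu_i')=o(1).
\end{equation}
The second integral is nonnegative. So the $w_i$ are bounded in $H^1_\loc$, and a
subsequence converges to some $w$, weakly in $H^1_\loc$ and strongly in $L^2$. Moreover,
the second integral is $O(\eps_i^2)$.

Let $K$ be a compact subset of $B_R'\setminus(Z\cup S)$. For large $i$, on $K$ we have
$P_i\ge1/C$ and $\nu_i'=0$. Hence $\nu_i(K)=O(\eps_i^2)$, and so $L_aw=0$ outside
$Z\cup S$. If instead $K\subset B_R'\cap Z\setminus S$ is compact, then on $K$ we have
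$P_i=0$ and $\nu_i'\ge\cH^n/C$. Hence $\int_K|w_i|\,d\cH^n=O(\eps_i)$, and $w$ has zero
trace on $Z$.

This settles types II and III, where $S\subset Z$. It also settles type I with $a\ge0$,
where $S$ has zero capacity.

\step2 Consider the very thin case. Now $\nu_i'=0$, so $L_aw$ is a nonpositive measure
supported on $S$. For a test function $\phi$, Poincar\'e's inequality on half-circles gives
\[
\int\rho^{-2}(\phi-\bar\phi)^2\,d\fm\le C\int|\nabla\phi|^2\,d\fm .
\]
So $\phi-\bar\phi$ is a limit in $H^1$ of functions vanishing near $S$, and
\[
\int\nabla(w-\bar w)\cdot\nabla\phi\,d\fm=\int\nabla w\cdot\nabla(\phi-\bar\phi)\,d\fm=0 .
\]
Thus $w-\bar w$ is a linear solution. As a function of $(\xi,\rho)$, with weight
$|\rho|^{1+a}$, the mean $\bar w$ has three properties.

First, $L_{1+a}\bar w$ is a nonpositive measure supported on $\{\rho=0\}$.

Second, $\bar w\ge0$ on $\{\rho=0\}$. Indeed, $w_i\ge0$ on the edge of $P_i$, which is a
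graph $t=g_i(\xi)$ with $g_i\to0$ in $C^1$. The functions $w_i(\xi,t+g_i(\xi),y)$ still
converge weakly to $w$. Their means are continuous and nonnegative on $\{\rho=0\}$, and
the trace is weakly continuous because $1+a\in(0,1)$.

Third, $\int\nabla\bar w\cdot\nabla(\zeta^2\bar w)\,d\fm\le0$ for every cut-off
$\zeta(\xi,\rho)$. This holds for $w$ by \eqref{e:cacc} and lower semicontinuity, and the
orthogonal part $w-\bar w$ contributes zero.

Now let $\phi(\xi,\rho)$ have nonnegative trace and agree with $\bar w$ outside a compact
set on which $\zeta=1$. Then
\[
\int\nabla\bar w\cdot\nabla(\phi-\bar w)\,d\fm
=\int\nabla\bar w\cdot\nabla(\zeta^2\phi)\,d\fm-\int\nabla\bar w\cdot\nabla(\zeta^2\bar w)\,d\fm\ge0 .
\]
This is the variational inequality of the zero obstacle problem.
\end{proof}

\subsection{Vanishing at points of frequency $\lambda$}

\begin{proposition}\label{p:vanish}
In the setting of Lemma~\ref{l:limit}, let $z_i\to z$ be points of the thin space such
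that, for some fixed $\varrho>0$,
\[
|v_i(x)|\le C|x-z_i|^\lambda\quad\text{in }B_\varrho(z_i)\subset B_R .
\]
Then $z\in S$ and $w=O(|x-z|^\beta)$.
\end{proposition}
\begin{proof}
Since $v_i\to q$, the function $q$ vanishes to order $\lambda$ at $z$, so $z\in S$. Let
$d_i$ be the signed distance from the edge of $P_i$. Then $\delta_i:=|d_i(z_i)|\to0$. Set
\[
\Theta_i:=\sup_{\delta_i<r\le\varrho}r^{-\beta}\sup_{B_r(z_i)}|v_i-P_i| .
\]
This is finite, because both $v_i$ and $P_i$ are bounded by $Cr^\lambda$ in $B_r(z_i)$ for
$r>\delta_i$. It suffices to show that $\Theta_i=O(\eps_i)$.

Suppose that $\Theta_i/\eps_i\to\infty$ along a subsequence. Pick $r_i$ at which half of
the supremum is attained. Then $r_i\to0$. Define
\[
\tilde v_i:=r_i^{-\lambda}v_i(z_i+r_i\,\cdot),\qquad
\tilde P_i:=r_i^{-\lambda}P_i(z_i+r_i\,\cdot),\qquad
\tilde\eps_i:=r_i^{\beta-\lambda}\Theta_i .
\]
For large $i$ we have $\eps_i\le\tilde\eps_i\le C$, and
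\begin{equation}\label{e:beta}
\sup_{B_1}|\tilde v_i-\tilde P_i|\ge\frac{\tilde\eps_i}2,\qquad
\sup_{B_r}|\tilde v_i-\tilde P_i|\le\tilde\eps_i\,r^\beta\quad
\text{for }\frac{\delta_i}{r_i}<r\le\frac\varrho{r_i}.
\end{equation}
Since $k+1>\lambda$, the source of $\tilde v_i$ is bounded by $o(\eps_i)|y|^{k-1}$.

Up to a subsequence, $d_i(z_i)/r_i\to\tau\in[-1,1]$ and $\tilde P_i\to q(t+\tau,y)$.
Also $\tilde v_i\to U$, an entire solution with $|U|\le C|x|^\lambda$. By (Z1), $U$ is
$\lambda$-homogeneous. By \eqref{e:beta},
\[
U(x)-q(t+\tau,y)=O(|x|^\beta)\quad\text{as }|x|\to\infty .
\]
Recall that $\beta<\lambda-1$. Comparing the terms of order $\lambda$ gives $U=q$, and
comparing those of order $\lambda-1$ gives $\tau\,\de_tq=0$. Hence $\tau=0$.

Consequently the parameters of $\tilde P_i$ tend to $\pi_0$, and $\tilde\eps_i\to0$ by the
first inequality in \eqref{e:beta}. Lemma~\ref{l:limit} now applies on every ball.
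A subsequence of $(\tilde v_i-\tilde P_i)/\tilde\eps_i$ converges in $L^2_\loc$ to some
$\tilde w\in\cL(\R^{n+1})$ with $|\tilde w|\le|x|^\beta$. By Lemma~\ref{l:rigid}(a),
$\tilde w=0$. Then \eqref{e:sup} gives $\sup_{B_1}|\tilde v_i-\tilde P_i|=o(\tilde\eps_i)$,
which contradicts \eqref{e:beta}.
\end{proof}

\section{Proof of the main result}

\subsection{Decay of the excess}

Fix $\ell\in(n-2,n-1)$ and a set $E\subset\Gamma_\lambda(u)$ on which \eqref{e:growth}
holds with a single constant. A radius $r$ is \emph{thick} at $x_0\in E$ if
\[
\cH^\ell_\infty(E\cap\bar B_r(x_0))\ge r^\ell/2,
\]
where $\cH^\ell_\infty$ is the infimum of $\sum(\operatorname{diam})^\ell$ over all
countable covers. The point $x_0$ is \emph{thick} if it has arbitrarily small thick radii.
By \cite[2.10.19(2)]{Fe}, $\cH^\ell$-almost every point of $E$ is thick.

A set $F\subset E$ of thick points is \emph{uniform} if:
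\begin{itemize}
\item[(U1)] $\inf_{x_0\in F}M(x_0,r)>0$ for every small $r>0$;
\item[(U2)] whenever $x_i\in F$ and $r_i\to0$, a subsequence of
$v(x_i+r_i\,\cdot)/M(x_i,r_i)$ converges locally uniformly to a nonzero
$\lambda$-homogeneous solution.
\end{itemize}
By Proposition~\ref{p:freq}, a single thick point is a uniform set.

Fix a nonresonant $\gamma\in(\lambda,k+1]$, and let $N$ be the integer with
$N<\gamma-\lambda<N+1$. The \emph{excess} of a function $w$ is
\[
A(w,r):=\inf\Big\{\sup_{B_r}|w-P_\pi|:\ \pi\text{ normalized of order }N,\ |p^r|\le\eta\Big\}.
\]
Letting $c\to0$ shows that $A(w,r)\le\sup_{B_r}|w|$.

\begin{proposition}\label{p:decay}
If $F$ is uniform, there are $C,r_0>0$ such that
\[
A(v(x_0+\cdot),r)\le Cr^\gamma\qquad\text{for all }x_0\in F,\ r\le r_0 .
\]
\end{proposition}
\begin{proof}
Fix $r_0$ so that the balls $B_{r_0}(x_0)$, $x_0\in E$, lie in a compact subset of $B_1$.
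If the claim fails, there are $x_i\in F$ and radii $\rho_i$, thick at $x_i$, such that
\[
\Theta_i:=\sup_{\rho_i\le r\le r_0}r^{-\gamma}A(v(x_i+\cdot),r)\to\infty .
\]
Pick $r_i\in[\rho_i,r_0]$ at which half of the supremum is attained. Then $r_i\to0$. Set
\[
v_i:=\frac{v(x_i+r_i\,\cdot)}{M(x_i,r_i)},\qquad
\eps_i:=\frac{\Theta_i\,r_i^\gamma}{M(x_i,r_i)}\le2 .
\]
By \eqref{e:scale},
\begin{equation}\label{e:worst}
A(v_i,1)\ge\frac{\eps_i}2,\qquad
A(v_i,R)\le\eps_iR^\gamma\quad\text{for }\frac{\rho_i}{r_i}\le R\le\frac{r_0}{r_i}.
\end{equation}
By \eqref{e:f}, the source of $v_i$ is bounded by
$C\Theta_i^{-1}r_i^{k+1-\gamma}\eps_i|y|^{k-1}=o(\eps_i)|y|^{k-1}$. Passing to a
subsequence, $\rho_i/r_i\to\rho_*\in[0,1]$, and by (U2) $v_i\to U$, a nonzero
$\lambda$-homogeneous solution.

\step1 \emph{$U$ is planar.} Suppose first that $\rho_*>0$. Let $K_i$ be the closure of
$r_i^{-1}(E\cap\bar B_{\rho_i}(x_i)-x_i)$. Up to a subsequence, $K_i$ converges in the
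Hausdorff distance to a compact set $K\subset\bar B_1'$. Every open cover of $K$
eventually covers $K_i$, so $\cH^\ell_\infty(K)\ge\rho_*^\ell/2>0$. By \eqref{e:growth},
and since the $v_i$ are bounded in $B_2$,
\begin{equation}\label{e:onK}
|v_i(x)|\le C|x-z|^\lambda\quad\text{in }B_1(z),\quad\text{for every }z\in K_i .
\end{equation}
Thus, for $z\in K$, we have $|U|\le C|x-z|^\lambda$ near $z$, hence everywhere by
homogeneity. By (Z1), $U$ is homogeneous about both $0$ and $z$, so it is invariant in the
direction $z$. Since $\ell>n-2$, the set $K$ spans at least $n-1$ dimensions. By (Z2),
$U=c\,q(x'\cdot e,y)$.

If $\rho_*=0$, then \eqref{e:worst} gives $R^\lambda A(U,1)=A(U,R)\le2R^\gamma$ for all
$R>0$. So $A(U,1)=0$, and by compactness $U$ is a normalized model in $B_1$. By
Proposition~\ref{p:model}(c), again $U=c\,q(x'\cdot e,y)$.

After a rotation, and after dividing $v_i$ and $\eps_i$ by $c$, we have $U=q$. In
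particular $\eps_i\le2A(v_i,1)\to0$.

\step2 \emph{The low modes vanish.} For each $R\in2^{\mathbb Z}$ with $R>\rho_*$, and for
large $i$, choose a model $P_{i,R}$, admissible in the definition of $A(v_i,R)$, with
\[
\sup_{B_R}|v_i-P_{i,R}|\le2\eps_iR^\gamma .
\]
These models converge to $q$. By compactness and Proposition~\ref{p:model}(c), their
parameters converge to $\pi_0$, after choosing the sign of $e$. By Lemma~\ref{l:limit} and
a diagonal argument,
\[
\frac{v_i-P_{i,R}}{\eps_i}\to w_R\in\cL(B_R)\quad\text{in }L^2(B_R),\qquad
|w_R|\le2R^\gamma .
\]
We claim that $\Pi w_R=0$ for $R\ge4$.

If $\rho_*>0$, then \eqref{e:onK} and Proposition~\ref{p:vanish} show that $K\subset S$ and
$w_R=O(|x-z|^\beta)$ at every $z\in K$. The claim follows from Lemma~\ref{l:rigid}(b).

Let $\rho_*=0$ and $R'<R$. In $B_{R'}$, the function $w_R-w_{R'}$ is the limit of
$(P_{i,R'}-P_{i,R})/\eps_i$. We apply Lemma~\ref{l:limit} and Proposition~\ref{p:vanish}
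with $P_{i,R'}$ in the role of $v_i$. Every $z\in S\cap B_{R'}$ is a limit of points $z_i$
of the edges of $P_{i,R'}$, and $|P_{i,R'}|\le C|x-z_i|^\lambda$. So
Lemma~\ref{l:rigid}(b) gives $\Pi w_R=\Pi w_{R'}$ in $B_{R'}$. Therefore the functions
$\Pi w_R$ are restrictions of a single $W\in\cL(\R^{n+1})$, and $|W|\le CR^\gamma$ in
$B_R$ for all $R\in2^{\mathbb Z}$. By Lemma~\ref{l:rigid}(a), $W=0$.

\step3 \emph{Conclusion.} Fix a large $R$. By Lemma~\ref{l:rigid}(c) there is $h\in T_N$
with
\[
\|w_R-h\|_{L^2(B_2)}\le CR^{\gamma-\lambda-N-1}.
\]
By Proposition~\ref{p:model}(b), $h$ is the derivative of $P_\pi$ at $\pi_0$ in a direction
$\dot\pi$ tangent to the normalized parameters. In a chart around $\pi_0$, add
$\eps_i\dot\pi$ to the parameter of $P_{i,R}$. We obtain normalized models $P_i'$ whose
parameters tend to $\pi_0$ and such that $(P_i'-P_{i,R})/\eps_i\to h$ uniformly in $B_2$.
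By \eqref{e:sup},
\[
A(v_i,1)\le\sup_{B_1}|v_i-P_i'|\le\big(CR^{\gamma-\lambda-N-1}+o(1)\big)\eps_i ,
\]
with $C$ independent of $R$. Since $\gamma<\lambda+N+1$, this contradicts \eqref{e:worst}
when $R$ is large.
\end{proof}

\subsection{Expansion at thick points}

\begin{proposition}\label{p:exp}
If $F$ is uniform, there are $C,r_0>0$ with the following property. For every $x_0\in F$
there is a normalized parameter $\pi=(c,e,p)$ of order $N$ with $1/C\le c\le C$,
$|p|\le C$, $g(0)=0$, and
\begin{equation}\label{e:exp}
|v(x_0+x)-P_\pi(x)|\le C|x|^\gamma\quad\text{in }B_{r_0}.
\end{equation}
\end{proposition}
\begin{proof}
All constants are uniform in $x_0\in F$. By (U2), $M(x_0,r/2)/M(x_0,r)\to2^{-\lambda}$
uniformly as $r\to0$. With (U1) and \eqref{e:growth}, this gives for small $r$
\begin{equation}\label{e:nondeg}
r^{(\lambda+\gamma)/2}\le M(x_0,r)\le Cr^\lambda .
\end{equation}
For small $r\in2^{\mathbb Z}$, Proposition~\ref{p:decay} provides normalized parameters
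$\pi_r=(c_r,e_r,p_r)$ with $|(p_r)^r|\le\eta$ and
\[
\sup_{B_r}|v(x_0+\cdot)-P_{\pi_r}|\le Cr^\gamma=o(M(x_0,r)).
\]
In particular $c_rr^\lambda$ is comparable to $M(x_0,r)$. By (U2), compactness and
Proposition~\ref{p:model}(c), as $r\to0$ we have uniformly
\[
(p_r)^r\to0,\qquad c_{r/2}/c_r\to1,\qquad e_{r/2}-e_r\to0,
\]
where the signs of the $e_r$ are chosen inductively.

By Proposition~\ref{p:model}(b), the map $\pi\mapsto P_\pi$ is bi-Lipschitz on normalized
parameters near $\pi_0$. We apply this at scale $r/2$, after a rotation and a division by
$c_r$, and obtain
\begin{equation}\label{e:cauchy}
|c_r-c_{r/2}|+c_r|e_r-e_{r/2}|+c_r\,|(p_r)^r-(p_{r/2})^r|\le Cr^{\gamma-\lambda}.
\end{equation}
So $c_r\to c$ with $|c_r-c|\le Cr^{\gamma-\lambda}$, and \eqref{e:nondeg} gives
$1/C\le c\le C$.

The operation $p\mapsto p^r$ multiplies each homogeneous component of $p$ by $r^j$ with
$j\le N<\gamma-\lambda$. By \eqref{e:cauchy}, that component changes by at most
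$Cr^{\gamma-\lambda-j}$ from $p_r$ to $p_{r/2}$, and these bounds are summable. Hence
$\pi_r$ converges to a normalized $\pi=(c,e,p)$ with $|p|\le C$ and
\[
|e-e_r|+|p^r-(p_r)^r|\le Cr^{\gamma-\lambda}.
\]
Moreover $g(0)=0$, since $|g_r(0)|\le Cr$. Finally $|P_\pi-P_{\pi_r}|\le Cr^\gamma$ in
$B_r$, and \eqref{e:exp} follows.
\end{proof}

Since $\pi$ is normalized and $g(0)=0$, we have $|p^r|\le Cr$. Therefore
\begin{equation}\label{e:first}
P_\pi(x)=c\,q(x'\cdot e,y)+O(|x|^{\lambda+1}).
\end{equation}

\subsection{Proof of Theorems~\ref{t:main} and \ref{t:an}}\

\step1 \emph{The exceptional set.} For each $\lambda\in\cF$, write $\Gamma_\lambda(u)$ as a
countable union of sets $E$ on which \eqref{e:growth} holds with a single constant. Let
$\Sigma(u)$ consist of the points with $\lambda(x_0)\notin\cF$ and, for each $E$, of the
points of $E$ that are not thick for any rational $\ell\in(n-2,n-1)$. Then $\Sigma(u)$ has
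dimension at most $n-2$.

Every $\gamma$ allowed in Theorem~\ref{t:main} is bounded above by a nonresonant exponent
not exceeding $k+1$. So it suffices to treat nonresonant $\gamma$. Item (i) follows from
Proposition~\ref{p:exp}, applied to a single thick point, and from \eqref{e:first}.

\step2 \emph{Decomposition into uniform sets.} Fix $E$, $\ell$ and a nonresonant
$\gamma_0\in(\lambda,\lambda+1)$ with $\gamma_0\le k+1$. By (i), for each thick point $z$
there are $c_z$, $e_z$ and an integer $j$ such that $1/j\le c_z\le j$ and
\[
|v(z+x)-c_z\,q(x'\cdot e_z,y)|\le j|x|^{\gamma_0}\quad\text{in }B_{1/j}.
\]
Split the thick points into countably many sets $F$ on which $j$ is constant and
$e_z\cdot e\ge9/10$ for a fixed unit vector $e$. Each $F$ satisfies (U1) and (U2). The
splitting does not depend on $\gamma$, and this is what will give $C^\infty$ hypersurfaces.
It remains to place each $F$ in one hypersurface.

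\step3 \emph{Compatibility of the jets.} Apply Proposition~\ref{p:exp} to $F$. For
$z\in F$ let $P_z$ be the resulting model, translated to $z$. By \eqref{e:first} we may
take its first two parameters to be $c_z$ and $e_z$.

In types I and II let $\mathcal T_z:=P_z(\cdot,0)$ and $\kappa:=\lambda$. In type III let
$\mathcal T_z$ be the density of $-L_aP_z$ and $\kappa:=\lambda-2s$. By
Proposition~\ref{p:model}(a), in a ball of fixed radius around $z$ we can write
\[
\mathcal T_z=D_z^\kappa\quad\text{on }\{D_z>0\},
\]
where $D_z$ is the signed distance from the edge times a smooth positive function. The
derivatives of $D_z$ of each order are bounded uniformly in $z$. Moreover $D_z(z)=0$, and
$\nabla D_z(z)$ is a positive multiple of $e_z$ of length at least $1/C$.

Let $z,\tilde z\in F$ with $|z-\tilde z|\le r$, where $r$ is small. By \eqref{e:exp},
$|P_z-P_{\tilde z}|\le Cr^\gamma$ in $B_{20r}(z)$. In type III this difference vanishes on
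the thin space and is $L_a$-harmonic elsewhere. A barrier then bounds it by
$Cr^{\gamma-2s}|y|^{2s}$ in $B_{15r}(z)$. So in all types
\[
|\mathcal T_z-\mathcal T_{\tilde z}|\le Cr^{\gamma-\lambda+\kappa}\quad\text{in }B':=B_r'(z+10re).
\]
In $B'$ both $D_z$ and $D_{\tilde z}$ are comparable to $r$. Taking $\kappa$-th roots, we get
$|D_z-D_{\tilde z}|\le Cr^{1+\gamma-\lambda}$ in $B'$.

Let $Q_z$ be the Taylor polynomial of $D_z$ of order $N+1$ at $z$. Since
$N+2>1+\gamma-\lambda$, the same bound holds for $Q_z-Q_{\tilde z}$ in $B'$. By the
equivalence of norms on polynomials,
\begin{equation}\label{e:whitney}
|\de^\alpha(Q_z-Q_{\tilde z})(z)|\le Cr^{1+\gamma-\lambda-|\alpha|}
\qquad\text{for }|\alpha|\le N+1 .
\end{equation}

\step4 \emph{The hypersurfaces.} The jets $Q_z$ are bounded and satisfy \eqref{e:whitney},
so they extend continuously to $\bar F$. Whitney's theorem \cite{Wh}, in its H\"older form
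\cite[Chapter~VI]{St}, gives $D\in C^{1+\gamma-\lambda}(\R^n)$ with Taylor polynomial $Q_z$
at each $z\in F$. Hence $F$ is contained in $\{D=0,\ \nabla D\ne0\}$, a hypersurface of
class $C^{1+\gamma-\lambda}$.

Let $k=\infty$. Then Step 3 applies to the same $F$ for arbitrarily large $\gamma$. Apply
its argument with $\tilde z=z$ to the models given by two exponents $\gamma<\gamma'$, and
let $r\to0$. This shows that the polynomial $Q_z$ for $\gamma$ is a truncation of the one
for $\gamma'$. We thus have a single family of infinite jets, satisfying Whitney's
conditions of every order on $\bar F$. By \cite{Wh} we can take $D\in C^\infty(\R^n)$.
This proves (ii).

\step5 \emph{Analytic obstacles.} If $\varphi$ is analytic, the series in
Lemma~\ref{l:ext} converges locally. Subtracting its sum from $u$ gives a solution of the
zero obstacle problem, which differs from $v$ by a function vanishing to infinite order on
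the thin space. This solution is not identically zero near a free boundary point, so it
vanishes to finite order there by Almgren's formula. Hence $\Gamma_*(u)=\Gamma(u)$, and
Theorem~\ref{t:an} follows from the case $k=\infty$. \qed

\begin{remark}\label{r:sharp}
Let $2m\le k<\infty$ and $j:=k+2-2m$. Every hypersurface $\cG$ of class $C^j$ is locally of
the form $\Gamma_{2m}(u)$ for a $C^{k+1}$ obstacle. Indeed, let $D$ be the Whitney
extension of the $j$-jet on $\cG$ of a defining function. Its derivatives of order $i>j$
are $o(\operatorname{dist}(\cdot,\cG)^{j-i})$. By Leibniz's rule, $\varphi:=-D^{2m}$ is of
class $C^{j+2m-1}=C^{k+1}$. The function $u=0$ solves \eqref{e:pb} for this obstacle, and
$\Gamma(u)=\Gamma_{2m}(u)=\cG$.
\end{remark}

\end{document}
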